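\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{A skein relation that classifies knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an integer $d$ with the following property. Any two distinct oriented knots in $S^3$ are distinguished by an invariant which is a polynomial of degree less than $d$ in the number of full twists put into any two parallel strands. In terms of braids, the algebras $\Q B_n/\big((\sigma_1^2-1)^d\big)$ carry a Markov trace which is a complete invariant of knots. It follows that Przytycki's skein modules of sufficiently high order distinguish all knots, and in particular detect the unknot. The same holds for knots in the solid torus. The proof is an induction on a modified hyperbolic volume. It rests on the fact that long twists are visible as short geodesics.
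\end{abstract}

\maketitle

\section{Introduction and Overview}

The theorems of Alexander and Markov turn the classification of links into a problem about the braid groups $B_n$. Jones \cite{J} showed how to obtain invariants from this. One imposes a polynomial relation on the generators $\sigma_i$ and constructs a Markov trace on the quotient algebras. Lambropoulou and Rourke \cite{LR} proved algebraic Markov theorems for link complements and closed $3$--manifolds, in order to make the same method available there. Its topological counterpart is Przytycki's theory of skein modules \cite{P}, where the relation may have any degree.

It is natural to ask how strong such invariants can be. Does every relation lose information about knots? The quadratic relation certainly does: it cannot distinguish mutants, and it identifies infinite families of knots \cite{K}. In this paper we show that one fixed relation of high degree loses nothing.

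\begin{defn}
Let $K$ be an oriented knot. A {\it twisting circle} for $K$ is a knot $c$, disjoint from $K$, which bounds a disc meeting $K$ transversely in two points of the same sign. Putting $n$ full twists into the two strands gives the {\it twist sequence} $K_n$, $n\in\Z$. A knot invariant $I$ has {\it twist degree less than $d$} if $I(K_n)$ is a polynomial in $n$ of degree less than $d$ for every twist sequence. Equivalently, $I$ satisfies the skein relation
\begin{equation}\label{skein}
\sum_{i=0}^d(-1)^i\binom di\, I(K_i)=0 .
\end{equation}
\end{defn}

Dean \cite{D} and Trapp \cite{Tr} showed that a Vassiliev invariant of order $k$ has twist degree at most $k$. Eisermann \cite{E} proved a converse, in which powers of arbitrary pure braids take the place of twists. The conjecture that Vassiliev invariants classify knots would separate two given knots by an invariant whose twist degree depends on the pair. Our bound does not depend on the knots.

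\begin{thm}[Classification Theorem]\label{main}
There is an integer $d$ such that any two non-isotopic oriented knots in $S^3$ are distinguished by a $\Q$--valued invariant of twist degree less than $d$.
\end{thm}

\noindent{\bf The main results:} Theorem \ref{main} is proved in Section 5. In Section 6 we deduce the corresponding statements for Markov traces, for skein modules and for the solid torus. To our knowledge, no skein relation of this kind was previously known even to detect the unknot.

The strategy is as follows. If $K$ contains a long twist, then the twisting circle is usually a short geodesic in the complement of $K$, so it can be recovered from $K$. This is the principle used by Bleiler, Hodgson and Weeks \cite{BHW} for cosmetic surgeries. Relation \eqref{skein} shortens long twists, and this lowers the volume. Since volumes are well ordered, one would like to argue as in the diamond lemma. The difficulty is that there is no sharp boundary between long and short twists. Changing one twist moves the boundary for all the others, and there may be arbitrarily many of them.

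In Section 2 we bound this interaction independently of the number of twists. In Section 3 we describe how twisting circles sit in the torus decomposition. In Section 4 we replace the volume by a well ordered {\it level}, which does not change when a very long twist is altered, and we attach to every knot a canonical set of twisting circles. In Section 5 we construct the invariants by induction on the level, using Lagrange interpolation along these circles.

Finally, a word on what is not proved. We do not compute $d$, and our method would give a very large value. The algebras involved are infinite dimensional for $n\ge3$, and we do not claim that the invariants are of finite type. So the theorem does not decide Vassiliev's conjecture. We treat knots and not links, and of the mixed braid groups $B_{m,n}$ of \cite{LR} we cover only $m=0$ and $m=1$.

\section{Drilling and filling many cusps}

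Hyperbolic manifolds are orientable and of finite volume. For a homology class $s$ on a cusp torus, let $N(s)$ be the square of its Euclidean length divided by the area of the torus. Thus $N$ is a quadratic form, the square of the normalized length.

\begin{thm}[Uniform drilling and filling]\label{unif}
There is a constant $N_0$ with the following properties, for every $k$.
\begin{enumerate}
\item Let $s_1,\dots,s_k$ be slopes on distinct cusps of a hyperbolic manifold $W$, with all $N(s_j)\ge N_0$. Then the filled manifold $M$ is hyperbolic, and the link of cores is isotopic to a union of geodesics $\gamma_1,\dots,\gamma_k$.
\item Let $\gamma_1,\dots,\gamma_k$ be distinct primitive closed geodesics in a hyperbolic manifold $M$, each of length at most $\pi/N_0$. Then they form a link with hyperbolic complement $W$. Let $s_j$ be their meridians.
\end{enumerate}
In both cases the length $\ell_j$ of $\gamma_j$ satisfies $\pi\le \ell_jN(s_j)\le4\pi$.
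\end{thm}

With a bound on $\sum\ell_j$ or on $\sum 1/N(s_j)$ this is due to Hodgson and Kerckhoff \cite{HK2,HK3} and to Futer, Purcell and Schleimer \cite{FPS}. Hamenst\"adt and J\"ackel \cite{HJ} allow many geodesics if they are sparsely distributed. We need the statement without these hypotheses, so we give a proof. It follows \cite{HK2}, with a weight inserted in the boundary identity, in the spirit of the inflexibility estimates of Brock and Bromberg \cite{BB}.

We consider finite volume cone-manifold structures on $M$ with the same angle $\alpha\le2\pi$ along all the $\gamma_j$. In such a structure let $\ell_j$ be the length of $\gamma_j$, let $A_j=\alpha\ell_j$, and let $d_{ij}$ be the distance from $\gamma_i$ to $\gamma_j$. The torus $T_j(r)$ of radius $r$ about $\gamma_j$ has area $A_j\sinh r\cosh r$. The letters $\kappa_1,\kappa_2,\dots$ denote universal positive constants.

\begin{lem}\label{block}
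Suppose that all $\ell_j\le1$, that the tubes of radius $R$ about the $\gamma_j$ are embedded and disjoint, and that the tori $T_j(R)$ have area at most $1$. If $R$ exceeds a universal constant, then for every $i$
\[
\sum_{j\ne i}A_je^{-2d_{ij}}\le\kappa_1e^{-R}A_i .
\]
\end{lem}

\begin{proof}
Let $u$ be the distance from $\gamma_i$ and put $G=\log\coth u$. Then $2e^{-2u}\le G\le3e^{-2u}$ where $u\ge1$. Shortest paths do not pass through cone points of angle less than $2\pi$. So Laplacian comparison bounds the Laplacian of $u$ above by $\coth u+\tanh u$, and $G$ is subharmonic away from the $\gamma_j$. That is, $\int\nabla\psi\cdot\nabla G\le0$ for every Lipschitz $\psi\ge0$ with compact support there.

Choose $\psi$ as follows. In the $i$th tube it is radial and rises from $0$ to $1$. In the $j$th tube, $j\ne i$, it is $0$ for $r\le1$ and rises to $1$ at $r=R$ with derivative $a/(\sinh r\cosh r)$; the constant $a$ exceeds $1$. Outside the tubes it is $1$, except for a cutoff deep in the cusps whose contribution tends to zero. Writing $g_j(r)$ for the mean of $G$ over $T_j(r)$, we obtain
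\[
\sum_{j\ne i}A_j\big(g_j(R)-g_j(1)\big)\le A_i .
\]
Clearly $g_j(1)\le3e^{2-2d_{ij}}$. On the other hand $u=d_{ij}-R$ at some point of $T_j(R)$. This flat torus has area at most $1$ and diameter at most $4e^R$, so it is covered by $\kappa_2e^R$ discs of radius $1$. All such discs have the same area. The disc about the given point therefore shows that $g_j(R)\ge\kappa_3e^{-R}e^{-2(d_{ij}-R)}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unif}]
We deform $\alpha$ from $0$ to $2\pi$ in case (1), and from $2\pi$ to $0$ in case (2). We use three facts from \cite{HK1,HK2}. See \cite[\S\S4--5]{FPS} for manifolds with further cusps.

\smallbreak
\noindent{\it Existence} \cite[\S\S1, 3, 5]{HK2}. The deformation can be continued, up to and including the final angle, as long as the volume is bounded and there are disjoint embedded tubes of radius bounded below. The volume is bounded when the $\ell_j$ are, by Schl\"afli's formula. As $\alpha\to0$ the structures tend to the complete structure on $W$, and $\alpha/\ell_j\to N(s_j)$.

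\smallbreak
\noindent{\it Packing} \cite[\S4]{HK2}. Let $R_*$ be the largest common radius of disjoint embedded open tubes. Then some $T_j(R_*)$ has area at least $1.69\sinh^2R_*/\cosh 2R_*$.

\smallbreak
\noindent{\it Boundary terms} \cite[\S2]{HK2}. Choose the parameter so that $\dot\alpha=-2\alpha$. The deformation is represented by a harmonic form $\omega=\eta+i*\!D\eta$, which is square integrable outside the tubes. The real $2$--form $\beta=*D\eta\wedge\eta$ satisfies $d\beta=\pm|\omega|^2\,d\mathrm{vol}$. Let $b_j(r)$ be its integral over $T_j(r)$, with the sign for which the sum of these terms is the integral of $|\omega|^2$ outside the tubes. In the $j$th tube $\omega$ is a standard form $\omega_m+z_j\omega_l$, with $z_j\in\mathbb C$, plus a correction, and
\begin{equation}\label{ode}
\frac{d\log(\ell_j/\alpha)}{d\log\alpha}=-\re z_j .
\end{equation}
The correction contributes non-positively to $b_j(r)$, and there are no cross terms. Evaluating $\beta$ on the standard forms, with $S=\sinh r$ and $C=\cosh r$, gives
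\begin{equation}\label{bt}
\frac{b_j(r)}{A_j}\le \frac1{S^2}+\frac{1-2\re z_j}{C^2}-\Big(2+\frac1{C^2}\Big)S^2|z_j|^2\le\frac3{S^2}-S^2|z_j|^2 .
\end{equation}

\smallbreak
Put $\varepsilon=1/N_0$. Initially all $\ell_j/\alpha\le\varepsilon$. Consider the part of the deformation on which each $\ell_j/\alpha$ has stayed within a factor $2$ of its initial value. There $A_j\le2\varepsilon\alpha^2$. The radius $R_*$ is continuous, and it is large at the start (by the Margulis lemma in case (2)). So, for small $\varepsilon$, the packing bound keeps it large, and we can choose $R<R_*$ with $e^{2R}=\kappa_4/(\varepsilon\alpha^2)$ for which Lemma \ref{block} applies.

Fix $i$. Let $f$ be the distance from the tube of radius $R$ about $\gamma_i$, measured after collapsing the tube of radius $1$ about each other $\gamma_j$ to a point. Then $f$ is $1$--Lipschitz and has a constant value $f_j$ on $T_j(1)$. Apply Stokes' theorem to $e^{-2f}\beta$ outside these tubes. Since $|\beta|\le|\eta||D\eta|\le\frac12|\omega|^2$, the term involving $df$ is dominated by $e^{-2f}|\omega|^2$. Hence
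\begin{equation}\label{weighted}
b_i(R)+\sum_{j\ne i}e^{-2f_j}b_j(1)\ge0 .
\end{equation}
For some chain of distinct indices $i=j_0,\dots,j_p=j$ we have $f_j\ge-R+\sum_q(d_{j_{q-1}j_q}-2)$. Sum over all chains, and apply Lemma \ref{block} at each step starting from the end. This gives
\[
\sum_{j\ne i}A_je^{-2f_j}\le e^{2R}\sum_{p\ge1}(e^4\kappa_1e^{-R})^pA_i\le\kappa_5e^RA_i .
\]
Now \eqref{bt} and \eqref{weighted} give $|z_i|\le\kappa_6e^{-R/2}\le\kappa_7\varepsilon^{1/4}\alpha^{1/2}$. By \eqref{ode} the total variation of $\log(\ell_i/\alpha)$ is at most $\kappa_8\varepsilon^{1/4}$, which is less than $\log2$ if $N_0$ is large. So the deformation reaches the final angle, and each $\ell_i/\alpha$ changes by a factor less than $2$.
\end{proof}

For a compact $3$--manifold with torus boundary, let $v$ be the total volume of its hyperbolic pieces. It is proportional to the Gromov norm, so it is subadditive under gluing along tori \cite{Th,So}. We fix $N_0\ge49$ large enough for Theorem \ref{unif} and for the next lemma, and call a slope {\it long} if $N\ge N_0$.

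\begin{lem}\label{tools}
Let $W$ be hyperbolic.
\begin{enumerate}
\item Filling any set of cusps along long slopes changes the form $N$ of each remaining cusp by a factor between $1/4$ and $4$.
\item For every slope $s$ we have $v(W)-v(W(s))\ge1/\max(N(s),N_0)$. If $s$ is long, this difference is at most $20/N(s)$.
\item An essential pair of pants in $W$ can be isotoped off all closed geodesics of length at most $4\pi/N_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a slope on a remaining cusp which is long both before and after the filling, and fill it too. By Theorem \ref{unif}, both values of $N$ lie between $\pi/\ell$ and $4\pi/\ell$, where $\ell$ is the length of the core. The directions of such slopes are dense.

(2) By \cite{HK3}, any class $s$ with $N(s)\ge N_0$, primitive or not, is a hyperbolic Dehn surgery coefficient, and the loss of volume is uniformly asymptotic to $\pi^2/N(s)$. So we may assume that the loss lies between $4/N(s)$ and $20/N(s)$. If $s$ is not long, choose an integer $q$ with $N_0\le N(qs)\le4N_0$. A finite manifold cover of the orbifold $W(qs)$ maps to $W(s)$ with the same degree. Hence $v(W(s))\le\operatorname{vol}W(qs)\le v(W)-1/N_0$.

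(3) The surface is isotopic to a totally geodesic one \cite{A1}. Each of its points then lies within a universal distance of a cusp of the thin part of $W$. A very short geodesic lies deep inside a Margulis tube.
\end{proof}

\section{Twist systems and the torus decomposition}

From now on $K$ is an oriented knot in $S^3$, and `circle' means twisting circle. We write $E(L)$ for the exterior of a link $L$. A {\it piece} is a piece of its torus (JSJ) decomposition, $X(L)$ is the disjoint union of the hyperbolic pieces, and $v(L)$ is their total volume. A homeomorphism between exteriors can be isotoped to an isometry on the hyperbolic pieces. So constructions made with their closed geodesics depend only on the isotopy class of the link.

The {\it root} of a prime knot is the piece containing the boundary torus. The other boundary tori of the root are its {\it companion tori}. For a composite knot, the piece containing the boundary torus is fibred by meridians, and the adjacent pieces are the roots of the prime summands. See \cite{Bu}.

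\begin{defn}
A {\it twist system} for $K$ is a link $C$ of circles, each of which bounds a disc as in Definition 1 that misses the other circles. On the boundary torus $T_c$ of $c\in C$ we have the {\it line of slopes} $s_c(n)=\mu_c-n\lambda_c$. For $x\in\Z^C$, surgery along the slopes $s_c(x_c)$ gives a knot $K_x$ in $S^3$.
\end{defn}

The cores form a twist system for $K_x$, which we again call $C$. It has the same exterior and the same lines of slopes, with the coordinates translated. The exterior $E(K\cup C)$ is irreducible, because every circle links $K$. The disc of $c$ meets it in an essential pair of pants $P_c$.

\begin{lem}\label{position}
After an isotopy, $P_c$ consists of a pair of pants in one piece $W$ together with at most three vertical annuli in Seifert pieces. Either $W$ contains the boundary torus of $K$, or $P_c$ reaches $K$ through an adjacent piece $\Sigma_K$ fibred by meridians of $K$. If $W$ is not hyperbolic, it is the exterior of a $(2,m)$--torus knot, $m$ odd, together with its braid axis. Moreover $c$ is of one of three types:
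\begin{itemize}
\item {\rm hyperbolic:} $W$ is hyperbolic and $T_c\subset\partial W$;
\item {\rm torus:} $W$ is Seifert fibred and $T_c\subset\partial W$;
\item {\rm companion:} $T_c$ lies in a Seifert piece $\Sigma\ne\Sigma_K$ adjacent to $W$, the fibre of $\Sigma$ is $\lambda_c$, and $\Sigma$ is not a cable space.
\end{itemize}
\end{lem}

\begin{proof}
Make $P_c$ meet the decomposing tori minimally. They cut it into one pair of pants $P_0$ and three chains of essential annuli, possibly empty. The annuli lie in Seifert pieces and may be taken vertical. The fibres of adjacent Seifert pieces differ, so each chain has at most one annulus. Every torus in $S^3$ separates. This gives the assertion about $\Sigma_K$, and shows that the two meridional curves of $\partial P_0$ lie on one torus of $\partial W$. The third curve links $K$ twice, so it lies on another torus.

If $W$ is Seifert fibred, then $P_0$ is horizontal and meets one boundary torus in a single curve. So $W$ is the mapping torus of a map of $P_0$ which exchanges the other two boundary curves. This is the exterior of a closed $2$--braid and its axis.

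If the third chain is not empty, it lies in a piece $\Sigma$ with fibre $\lambda_c$. Were $\Sigma$ a cable space, $c$ would be a regular fibre of a fibred solid torus with an exceptional core. Two such fibres have non-zero linking number, whereas $\operatorname{lk}(c,\lambda_c)=0$.
\end{proof}

Two circles in the same Seifert piece are both of companion type. Their longitudes then cobound an annulus in $E(K\cup C)$, and we call them {\it parallel}.

\begin{lem}\label{seifert}
Fill some hyperbolic circles of $C$ along long slopes, and some pairwise non-parallel circles of the other two types along any slopes of their lines. The hyperbolic pieces of the result are those of $E(K\cup C)$, with the chosen cusps filled.
\end{lem}

\begin{proof}
Hyperbolic pieces stay hyperbolic by Theorem \ref{unif}. For a circle of companion type the filling adds a regular fibre to $\Sigma$, and the result has incompressible boundary since $\Sigma$ is not a cable space. For a circle of torus type, $W$ becomes the exterior of a torus knot or of the unknot, whose meridian is the fibre of $\Sigma_K$ (if $\Sigma_K$ is present). In the case of the unknot the fibration of $\Sigma_K$ extends over it. The enlarged $\Sigma_K$ still contains the boundary torus of $K$, so it is a solid torus only if it is the whole manifold. Thus the boundary tori of all hyperbolic pieces remain incompressible, and all other pieces remain Seifert fibred.
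\end{proof}

In particular, the twist sequence of a single non-hyperbolic circle has one of two forms. For torus type, $K_n=K'\,\#\,T(2,m+2n)$. For companion type, $K_n=K'\,\#\,J_n$, where the $J_n$ are prime knots with the same root $W$ and the same meridian. They differ by regluing the exterior of one companion, using Dehn twists about $\lambda_c$.

For a hyperbolic circle $c\in C$ put $N_c(n)=N(s_c(n))$, computed in $X(K\cup C)$. We write $N^C_c$ when the system must be specified. If $\tau+iH$ is the cusp shape, then $N_c(n)=((n-\tau)^2+H^2)/H\ge2|n-\tau|$. Hence
\begin{equation}\label{count}
\#\{n:N_c(n)\le B\}\le B+1 .
\end{equation}
The maximal cusp meets the totally geodesic pair of pants in area at most $2\pi$, so $\lambda_c$ has length at most $2\pi$ on its boundary. This boundary has area at least $\sqrt3/2$. Therefore
\begin{equation}\label{step}
\big|\sqrt{N_c(n+1)}-\sqrt{N_c(n)}\big|\le7 .
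\end{equation}

A twist system is {\it hyperbolic} if all its circles are. A {\it short circle} of $K$ is a closed geodesic in $X(K)$ of length at most $\pi/N_0$ which is a twisting circle. We say that a curve {\it bounds in a root} if it cobounds a pair of pants there with two coherently oriented meridians.

\begin{lem}\label{short}
A closed geodesic in $X(K)$ of length at most $\pi/N_0$ is a short circle if and only if it lies in the root of a prime summand and bounds there. Any set $C$ of short circles is a hyperbolic twist system, and $N_c(0)\ge\pi/\ell(c)\ge N_0$ for $c\in C$.
\end{lem}

\begin{proof}
The first statement follows from Lemma \ref{position} and Theorem \ref{unif}. For the second, drill out $C$. Theorem \ref{unif} gives the inequality. Now fill in all the circles except $c$. They become geodesics of length at most $4\pi/N_0$ in $X(K\cup c)$, so the disc of $c$ avoids them by Lemma \ref{tools}(3).
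\end{proof}

\section{The level and the core of a knot}

Put $\Delta=72N_0$ and $\delta=1/\Delta$. Let $C$ be a twist system for $K$. For $x\in\Z^C$ and $S\subset C$, let $V(x,S)$ be the value of $v$ on the link obtained by twisting $x_c$ times along each $c\notin S$ and keeping the circles of $S$ as components.

\begin{defn}
The {\it heights} of the system and of the knot are
\[
h(K,C)=\min_{x\in\Z^C}\ \max_{S\subset C}\ \big(V(x,S)-\delta|S|\big),\qquad h(K)=\min_Ch(K,C).
\]
\end{defn}

Note that $h(K_y,C)=h(K,C)$ for all $y\in\Z^C$. The minima exist for the following reason. If $S$ attains the maximum, then every circle of $S$ is hyperbolic in the corresponding link, since otherwise Lemma \ref{seifert} would let us remove it without losing volume. A hyperbolic manifold with $k$ cusps has volume at least $k$ \cite{A2}. So all the maxima have the form $v-\delta k$, where $v$ is a finite sum of hyperbolic volumes and $0\le k\le v$. These sums are well ordered, by the theorem of J{\o}rgensen and Thurston \cite{Th}, and $k$ is bounded when $v-\delta k$ is. Hence the maxima lie in a well ordered set.

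Suppose that $C$ has no parallel circles, that $c\notin S$ is hyperbolic, and that $x$ gives long slopes on all the other hyperbolic circles. Then Lemmas \ref{tools} and \ref{seifert} give
\begin{align}
V(x,S\cup c)-V(x,S)&\ge2\delta&&\text{if }N_c(x_c)\le\Delta/8,\label{dear}\\
V(x,S\cup c)-V(x,S)&<\delta&&\text{if }N_c(x_c)\ge100\Delta.\label{cheap}
\end{align}

\begin{lem}\label{minimizer}
If $C$ has no parallel circles, then $h(K,C)$ is attained at some $x$ with $N_c(x_c)\ge4N_0$ for all hyperbolic $c$.
\end{lem}

\begin{proof}
Take any minimizing $x$, and let $\Theta$ be the set of hyperbolic circles at which the inequality fails. By \eqref{step} we can change the coordinates in $\Theta$ to get $x'$ with $4N_0\le N_c(x'_c)\le9N_0=\Delta/8$ for $c\in\Theta$. By \eqref{dear}, the maximum for $x'$ is attained at some $S\supset\Theta$. For such $S$ we have $V(x',S)=V(x,S)$. So $x'$ is also minimizing.
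\end{proof}

\begin{lem}\label{drop}
The height $h(K)$ is attained by a hyperbolic system. If $C$ is any hyperbolic system and $N_c(0)\le\Delta/8$ for some $c\in C$, then $h(K)<h(K,C)$.
\end{lem}

\begin{proof}
If $c$ is parallel to $c'$, twists along $c$ can be transferred to $c'$, so deleting $c$ does not raise $h(K,C)$. When there are no parallel circles, take $x$ as in Lemma \ref{minimizer}. By Lemma \ref{seifert}, the numbers $V(x,S)$ do not depend on the non-hyperbolic coordinates. So we may delete all non-hyperbolic circles, and what remains is a hyperbolic system.

For the second statement take $x$ as in Lemma \ref{minimizer}, and let $x'$ be $x$ with $x_c$ replaced by $0$. For $c\notin S$, \eqref{dear} gives
\[
V(x',S)-\delta|S|\le V(x,S\cup c)-\delta|S\cup c|-\delta\le h(K,C)-\delta .
\]
Hence $h(K,C\setminus c)<h(K,C)$.
\end{proof}

Taking $S=C$ shows that $h(K,C)\ge|C|/2$ for a hyperbolic system. So the following definition makes sense.

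\begin{defn}
A system is {\it optimal} if it is hyperbolic, attains $h(K)$, and has the largest number $k(K)$ of circles subject to this. By Lemma \ref{drop} and Theorem \ref{unif}, an optimal system is isotopic to a set of short circles. The {\it core} $\Omega(K)$ is the set of short circles that belong to every optimal system. The {\it level} of $K$ is the triple
\[
\rho(K)=\big(h(K),\,-k(K),\,|\Omega(K)|\big).
\]
\end{defn}

We order levels lexicographically. They are well ordered, since $|\Omega(K)|\le k(K)\le2h(K)$.

\begin{lem}\label{add}
A short circle $c$ of length at most $\pi/(100\Delta)$ belongs to $\Omega(K)$.
\end{lem}

\begin{proof}
Suppose that an optimal system $C$ omits $c$. By Lemma \ref{short}, $C'=C\cup c$ is a hyperbolic system and $N^{C'}_c(0)\ge100\Delta$. Take $x\in\Z^C$ as in Lemma \ref{minimizer} and put $x_c=0$. By Lemma \ref{tools}(1), all the slopes of $x$ are long in $X(K\cup C')$. By \eqref{cheap}, the maximum over $S\subset C'$ is attained with $c\notin S$. So $h(K,C')\le h(K,C)$, contradicting the maximality of $|C|$.
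\end{proof}

Given $K$, write $\Omega=\Omega(K)$ and put
\[
Y(K)=\{y\in\Z^\Omega:\rho(K_y)<\rho(K)\},\qquad Z_c=\{n:N_c^\Omega(n)\le400\Delta\}.
\]
By \eqref{count} each $Z_c$ has at most $D=400\Delta+1$ elements. (We may take $N_0$ to be an integer.) We call $y$ {\it generic} if $y\notin Y(K)$.

\begin{lem}\label{flat}
Let $y\in\Z^\Omega$.
\begin{enumerate}
\item We have $\rho(K_y)\le\rho(K)$. If $y$ is generic, then $\Omega(K_y)=\Omega$.
\item If $N^\Omega_c(y_c)\le\Delta/32$ for some $c$, then $y\in Y(K)$.
\item Suppose that $y\in Y(K)$, and that $y'_c=y_c$ whenever $y_c\in Z_c$. Then $y'\in Y(K)$.
\end{enumerate}
\end{lem}

\begin{proof}
Every optimal system $C$ of $K$ contains $\Omega$. So it is a hyperbolic system for $K_y$, of the same height. We extend $y$ by zero to larger systems.

(1) It follows that the first two entries of $\rho(K_y)$ do not exceed those of $\rho(K)$. Suppose they are equal. Then every optimal system $C$ of $K$ is optimal for $K_y$, and $N_c^C(y_c)>\Delta/8$ by Lemma \ref{drop}. Let $U$ be the union of these systems. By Lemmas \ref{short} and \ref{tools}(1), $N^U_c(y_c)>\Delta/32>N_0$ for all $c\in U$. So $U$ is a link of distinct geodesics in $X(K_y)$, and the systems $C$ still have intersection $\Omega$ there. Hence $\Omega(K_y)\subset\Omega$, which proves (1).

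(2) For an optimal $C$ we have $N_c^C(y_c)\le\Delta/8$, by Lemma \ref{tools}(1). So $h(K_y)<h(K)$ by Lemma \ref{drop}.

(3) If (2) applies to $y$, it applies to $y'$. Otherwise $\Omega$ is a geodesic link in $X(K_y)$, and each $c$ with $y_c\notin Z_c$ has length less than $\pi/(100\Delta)$. By Lemma \ref{add} these circles belong to $\Omega(K_y)$. Applying (1) to $K_y$ gives $\rho(K_{y'})\le\rho(K_y)$.
\end{proof}

\begin{lem}\label{sums}
\begin{enumerate}
\item If $K=J_1\#\cdots\#J_r$, then $\rho(K)=\sum\rho(J_i)$ and $\Omega(K)$ is the disjoint union of the $\Omega(J_i)$. A point is generic for $K$ if and only if its components are generic for the $J_i$.
\item Let $K_n$ be the twist sequence of a non-hyperbolic circle $c$. Then $\Omega(K)\cup c$ is a twist system, and the level, the core, the sets $Z_{c'}$ and the set $Y$ are the same for all the $K_n$.
\end{enumerate}
\end{lem}

\begin{proof}
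(1) By Lemma \ref{short}, the short circles of $K$ are those of its summands. The function $v$ is additive under connected sum, and hence so is the height of a system of short circles. So the optimal systems of $K$ are the unions of optimal systems of the $J_i$. This gives the first sentence. The second follows from it and Lemma \ref{flat}(1).

(2) By Lemma \ref{seifert} and the description following it, $X(K_n)=X(K\cup c)$ for all $n$. The hyperbolic roots of the prime summands, and their meridians, do not depend on $n$. So all the $K_n$ have the same short circles. Let $C$ be a set of these. Their discs lie in hyperbolic roots and in $\Sigma_K$, so they miss $c$. The disc of $c$ misses $C$ by Lemma \ref{tools}(3). Thus $C\cup c$ is a twist system. By Lemmas \ref{seifert} and \ref{minimizer}, $X(K_n\cup C)$ and $h(K_n,C)$ do not depend on $n$. Hence neither do the level, the core and the $Z_{c'}$.

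Finally let $y\in\Z^\Omega$. If Lemma \ref{flat}(2) applies, then $y\in Y(K_n)$ for all $n$. If not, the slopes of $y$ are long, so $c$ is non-hyperbolic for $K_y$. By what we have just proved, the level of $(K_n)_y=(K_y)_n$ does not depend on $n$.
\end{proof}

\section{Construction of the invariants}

We first set up the interpolation. Fix $K$, with $\Omega$, $Z_c$ and $Y=Y(K)$ as above. For $A\subset\Omega$ and $z\in\prod_{c\in A}Z_c$, the {\it face} $F_z$ is the set of $y\in\Z^\Omega$ with $y|_A=z$. Let $F(y)$ be the smallest face containing $y$. Lemma \ref{flat}(3) says that $F(y)\subset Y$ whenever $y\in Y$.

Let $\pi_c$ be Lagrange interpolation in the variable $y_c$ at the nodes $Z_c$, with $\pi_c=0$ if $Z_c$ is empty. Let $e_z$ be the product over $c\in A$ of the Lagrange basis polynomials of the nodes $z_c$. For a function $f$ on $Y$ define
\[
E_Kf=\sum_{F_z\subset Y}e_z\cdot\prod_{c\notin A}(1-\pi_c)\,f(z,\cdot),\qquad
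B_K(y)=\sum_{F_z\not\subset Y}e_z(y)^2\prod_{c\notin A}\ \prod_{n\in Z_c}(y_c-n)^2 .
\]
Both constructions depend only on $Y$ and the $Z_c$, and they commute with translations and permutations of the coordinates. Each value of $E_Kf$ is a finite linear combination of values of $f$.

\begin{lem}\label{interp}
We have $E_Kf=f$ on $Y$. The polynomial $B_K$ vanishes on $Y$, is positive at generic points, and has degree at most $2D$ in each variable.
\end{lem}

\begin{proof}
In both sums the term indexed by $z$ vanishes at $y$ unless $F_z\subset F(y)$. So for $y\in Y$ only faces contained in $Y$ contribute. This gives $B_K(y)=0$. It also shows that, after extending $f$ arbitrarily to $\Z^\Omega$, we may compute $E_Kf(y)$ by summing over all faces. That sum is the expansion of $\prod_c(\pi_c+(1-\pi_c))f=f$. If $y$ is generic, the term of $B_K(y)$ belonging to $F(y)$ is positive.
\end{proof}

\begin{defn}
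A $\Q$--valued knot invariant $\Phi$ is {\it tame} if the following two conditions hold.
\begin{enumerate}
\item For every $K$, the function $y\mapsto\Phi(K_y)$ agrees at the generic points of $\Z^{\Omega(K)}$ with a polynomial of degree at most $3$ in each variable.
\item On the twist sequence of every non-hyperbolic circle, $\Phi$ is a polynomial of degree at most $3$.
\end{enumerate}
\end{defn}

\begin{thm}[Extension Theorem]\label{extend}
Put $d=2D+4$. Let $\Phi$ be tame and let $\rho$ be a level. There is an invariant $I$ of twist degree less than $d$ which vanishes on knots of level less than $\rho$, and which equals $B_K(0)\Phi(K)$ on knots $K$ of level $\rho$.
\end{thm}

\begin{proof}
Put $b(K)=B_K(0)\Phi(K)$ if $\rho(K)=\rho$, and $b(K)=0$ otherwise. Define $I$ by transfinite recursion on the level:
\begin{equation}\label{def}
I(K)=(E_Kf_K)(0)+b(K),\qquad\text{where }f_K(y)=I(K_y)\text{ for }y\in Y(K).
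\end{equation}
This is a knot invariant, and it has the stated values on levels up to $\rho$.

Every twist sequence has a largest level. For a non-hyperbolic circle the level is constant, by Lemma \ref{sums}(2). For a hyperbolic circle $c$, choose a member $K$ of the sequence with $N_c(0)>400\Delta$. Then $c\in\Omega(K)$ by Lemma \ref{add}, and $K$ has the largest level by Lemma \ref{flat}(1). We prove by induction on this largest level that $I$ is a polynomial of degree less than $d$ on the sequence.

Suppose first that $c$ is hyperbolic, and choose $K$ as above. Each coordinate line contained in $Y(K)$ is a twist sequence of smaller level. So, by induction, $f_K$ is a polynomial of degree less than $d$ in each variable on every face contained in $Y(K)$. Hence $E_Kf_K$ is such a polynomial on $\Z^\Omega$. If $y$ is generic, then $K_y$ has the same level and core as $K$, and its sets $Y$ and $Z_c$ are those of $K$, translated. So \eqref{def} gives
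\[
I(K_y)=(E_Kf_K)(y)+B_K(y)q(y).
\]
Here $q$ is the polynomial provided by tameness if $\rho(K)=\rho$, and $q=0$ otherwise. By Lemma \ref{interp} the same formula holds for $y\in Y(K)$. Its right hand side has degree less than $d$ in each variable, in particular in $y_c$.

Suppose now that $c$ is not hyperbolic. By Lemma \ref{sums}(2), formula \eqref{def} reads
\[
I(K_n)=\sum_{y\in Y}a_y\,I\big((K_y)_n\big)+b(K_n),
\]
where the sum is finite, and $Y$ and the $a_y$ do not depend on $n$. Each $(K_y)_n$ is a twist sequence of smaller level, to which the inductive hypothesis applies. The level of $K_n$ and the number $B_{K_n}(0)$ do not depend on $n$ either. So $b(K_n)$ has degree at most $3$.
\end{proof}

It remains to find enough tame invariants. Different twistings can give the same knot, because of symmetries, and we must separate the orbits of these symmetries in bounded degree.

\begin{lem}\label{orbits}
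Let $\Gamma$ be a finite abelian group of maps of $\Z^C$, each a permutation of the coordinates followed by a translation. Any two orbits are separated by a $\Gamma$--invariant rational polynomial of degree at most $2$ in each variable.
\end{lem}

\begin{proof}
Let $O$ be the union of the two orbits. By averaging, it is enough to show that every function on $O$ is the restriction of a polynomial of degree at most $2$ in each variable. By taking products over the orbits of $\Gamma$ on $C$, we may assume that $\Gamma$ is transitive on $C$. An element fixing one coordinate then fixes all of them. It is a translation of finite order, hence trivial. So $\Gamma$ acts freely on $C$.

We must show that the tensors $\bigotimes_c(1,y_c,y_c^2)$, $y\in O$, are linearly independent. A set of vectors {\it splits} if it is the union of two non-empty subsets whose spans meet only in $0$. The splitting theorem of Lovitz and Petrov \cite{LP} says that a set of at least two product tensors splits if the dimension of its span is at most $\sum_c(d_c-1)$, where $d_c$ is the dimension of the span of their $c$th factors.

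If our tensors are dependent, their matroid has a connected component $O'$ with at least two elements, and $O'$ does not split. The group $\Gamma$ permutes the components. So the stabilizer $\Gamma'$ of $O'$ has at most two orbits on it, and $|O'|\le2|\Gamma'|$. Some coordinate $c$ is not constant on $O'$. It takes more than three values, since otherwise $O'$ would split. Thus $d_c=3$, and the same holds for all $|\Gamma'|$ coordinates in the $\Gamma'$--orbit of $c$. Then $\sum(d_c-1)\ge|O'|$, so $O'$ splits. This is a contradiction.
\end{proof}

\begin{lem}\label{tame}
Any two distinct oriented knots are distinguished by a tame invariant.
\end{lem}

\begin{proof}
Let $J$ be a prime knot which is not a $(2,m)$--torus knot. Let $W$ be its root and $\Omega\subset W$ its core. Consider the companion tori which carry a curve that bounds in $W$. Such a curve is the meridian of the companion solid torus. Push it slightly out of $W$, and let $A$ be the resulting set of circles, one for each such torus. By Lemma \ref{position} these are the circles of companion type, and by Lemma \ref{tools}(3) the link $C=\Omega\cup A$ is a twist system.

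Call $w\in\Z^C$ generic if its restriction to $\Omega$ is generic. The {\it family} of $J$ consists of the knots $J_w$ with $w$ generic. Such a knot is prime, and its root is obtained from $W\setminus\Omega$ by long fillings. It has the same core $\Omega$, by Lemmas \ref{flat}(1) and \ref{sums}(2). It has the same set $A$, because by Lemma \ref{tools}(3) a curve on a companion torus bounds in the root if and only if it bounds in $W\setminus\Omega$. So distinct families are disjoint.

We claim that there is a group $\Gamma$ as in Lemma \ref{orbits} such that two generic points give the same knot exactly when they lie in one orbit. If $W$ is Seifert fibred, then $C$ is empty unless $J$ is a $(2,m)$--cable. In that case the family consists of the distinct $(2,m+2n)$--cables of one companion. So we may take $\Gamma$ trivial.

Let $W$ be hyperbolic. Consider the orientation preserving homeomorphisms of $E(J\cup C)$ which preserve the oriented meridian of $J$ and permute the lines of slopes. They act on $\Z^C$ by permutations and translations, and we let $\Gamma$ be the resulting group. Points in one orbit give the same knot. Conversely, an equivalence between two members of the family can be isotoped to preserve $\Omega$ and $A$, so it gives an element of $\Gamma$. Each of these homeomorphisms induces an isometry of $W\setminus\Omega$. This isometry acts on the cusp torus of $J$ by a translation, and is determined by it. So the isometries form a finite abelian group. If the isometry is the identity, then the homeomorphism acts trivially on $\Z^C$. This is clear for the coordinates in $\Omega$. For those in $A$ it holds because a homeomorphism of the exterior of a companion preserves its longitude. Thus $\Gamma$ is finite abelian, and the claim is proved.

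Now consider the $\Q$--valued functions $\varphi$ on prime knots with the following two properties. On each family, $\varphi(J_w)$ is given at generic points by a polynomial of degree at most $2$ in each variable. On the $(2,m)$--torus knots, $\varphi(T(2,m))=(m^2-1)(p+qm)$ for some constants $p,q$. These functions form a vector space. No prime knot is a common zero of them, and they separate prime knots by Lemma \ref{orbits}. For such a $\varphi$ and $t\in\Q$ put
\[
\Phi(K)=\prod_J\big(1+t\varphi(J)\big),
\]
the product being over the prime summands of $K$, with multiplicity. The first condition for tameness holds by Lemma \ref{sums}(1). The second holds by the description of twist sequences after Lemma \ref{seifert}. Note here that the formula for $\varphi(T(2,m))$ gives $0$ for the unknots $m=\pm1$.

Given $K\ne K'$, choose $\varphi$ taking distinct non-zero values on the distinct prime summands of $K$ and $K'$. By unique factorization of oriented knots, $\Phi(K)$ and $\Phi(K')$ are different polynomials in $t$. So they differ for some $t\in\Q$.
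\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K\ne K'$, with $\rho(K')\le\rho(K)=\rho$. Recall that $B_K(0)>0$. If $\rho(K')<\rho$, or if $B_K(0)\ne B_{K'}(0)$, apply Theorem \ref{extend} with $\Phi=1$. Otherwise apply it with the invariant $\Phi$ of Lemma \ref{tame}. In each case $I(K)\ne I(K')$.
\end{proof}

\section{Markov Traces, Skein Modules, the Solid Torus}

Throughout this section $d$ is the integer of Theorem \ref{main}.

\bigbreak
\noindent$\bullet$ {\bf Markov traces.} Let $H_n(d)$ be the quotient of $\Q B_n$ by the relations $(\sigma_i^2-1)^d=0$.

\begin{thm}[A complete Markov trace]\label{trace}
There are $\Q$--linear maps $\operatorname{tr}_n\colon H_n(d)\to\R$, satisfying
\[
\operatorname{tr}_n(ab)=\operatorname{tr}_n(ba),\qquad\operatorname{tr}_{n+1}(a\sigma_n^{\pm1})=\operatorname{tr}_n(a)\qquad(a,b\in H_n(d)),
\]
such that two braids whose closures are knots are Markov equivalent if and only if they have the same trace.
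\end{thm}

\begin{proof}
Let $\mathcal S$ be the $\Q$--vector space spanned by oriented knots, modulo the relations \eqref{skein}. By Theorem \ref{main}, distinct knots have distinct classes in $\mathcal S$. Since $\mathcal S$ has countable dimension, it embeds $\Q$--linearly in $\R$. Define the trace of a braid to be the image of its closure if this is a knot, and $0$ otherwise. The closures of the braids $a\sigma_i^{2j}b$, $j\in\Z$, all have the same number of components, and they form a twist sequence when they are knots. So the trace descends to $H_n(d)$.
\end{proof}

\noindent$\bullet$ {\bf Skein modules.} Przytycki's $(r+1)$st skein module \cite{P} is spanned by oriented links, modulo the relations $\sum_{i=0}^rb_iL_i=0$. Here $L_i$ has $i$ half twists in two parallel strands. We take it over the ring $\Z[b_0^{\pm1},b_1,\dots,b_{r-1},b_r^{\pm1}]$.

\smallbreak
{\it For $r\ge2d$, distinct oriented knots have distinct classes in this skein module of $S^3$.}
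\smallbreak

Indeed, specialize $\sum b_ix^i$ to $(x^2-1)^d(x-1)^{r-2d}$. The link invariant of Theorem \ref{trace} satisfies the specialized relation.

\bigbreak
\noindent$\bullet$ {\bf The solid torus.} Knots in the solid torus $V$ are the closures of mixed braids in $B_{1,n}$ \cite{LR}.

\smallbreak
{\it Any two non-isotopic oriented knots $P,P'$ in $V$ are distinguished by an invariant of twist degree less than $d$.}
\smallbreak

Choose a non-invertible hyperbolic knot $J$ whose exterior is not one of the geometric pieces of $V\setminus P$ or $V\setminus P'$. All but finitely many of Trotter's pretzel knots \cite{Tro} will do. Embed $V$ in $S^3$ as a neighbourhood of $J$. The embedding takes twist sequences to twist sequences, so by Theorem \ref{main} it is enough to show that the images of $P$ and $P'$ are different knots.

This is clear if both lie in balls in $V$. In general, $E(J)$ occurs exactly once among the pieces of the image of $P$ if $P$ does not lie in a ball, and does not occur if it does. The same holds for $P'$. So in the remaining cases an equivalence between the images could be isotoped to preserve $V$. It would preserve the longitude of $J$, with its orientation since $J$ is not invertible. Its restriction to $V$ would then be isotopic to the identity, and $P$ would be isotopic to $P'$.

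As in Theorem \ref{trace}, it follows that the quotients of the algebras $\Q B_{1,n}$ by the relations $(\sigma_i^2-1)^d=0$ carry a Markov trace which is a complete invariant of knots in the solid torus.

\end{document}
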